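\documentclass[a4paper,leqno,12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\usepackage{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\bC}{\mathbb C}
\newcommand{\bQ}{\mathbb Q}
\newcommand{\bP}{\mathbb P}
\newcommand{\cC}{\mathcal C}
\newcommand{\cE}{\mathcal E}
\newcommand{\cM}{\mathcal M}
\newcommand{\cP}{\mathcal P}
\newcommand{\cV}{\mathcal V}
\newcommand{\End}{\operatorname{End}}

\begin{document}

\title[Monodromy and moduli of Jacobians with endomorphisms]
{Ceresa normal function, monodromy and the number of moduli of
Jacobians with endomorphisms}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $Z$ be a subvariety of $\cM_g$ whose very general member has simple
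Jacobian, and let $m$ be the dimension of an irreducible constituent of its
connected monodromy representation. We prove that $\dim Z\leq 3m/2$, whatever
the genus, and that $\dim Z\leq m-1$ if the Hodge bundle has a nonzero flat
subbundle. It follows that simple Jacobians with multiplication by a number
field of degree $n$ have at most $3g/n$ moduli. If some embedding of the field
does not occur in the holomorphic forms, the bound is $2g/n-1$, and it is
attained by cyclic covers of the line. The proof combines the Ax--Schanuel
theorem for the Ceresa normal function with a rigidity statement for Massey
products of forms with constant periods.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Let $\cM_g$ be the moduli space of smooth complex projective curves of genus
$g\geq2$. The Jacobian of a very general curve has no endomorphisms other than
the integers. We study the following problem: how many moduli can a family of
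curves have, if its Jacobians have multiplication by a number field of degree
$n$?

Ciliberto, van der Geer and Teixidor i Bigas proved that for $n\geq2$ there
are at most $2g-2$ moduli \cite{CGT}; see also \cite{CG}. The known families
with simple Jacobians and large $n$ are much smaller. Cyclic covers of $\bP^1$
of prime degree have $2g/n-1$ moduli, and the dihedral covers studied in
\cite{El}, \cite{NOPS} have $2g/n+1$. We know of no published upper bound that
depends only on $g/n$. Such a bound is proved here, as a consequence of a
statement on monodromy.

An abelian variety is called \emph{isotypic} if it is isogenous to a power of a
simple one. Let $Z\subset\cM_g$ be an irreducible subvariety of positive
dimension whose very general member $C$ has isotypic Jacobian. Then all the
irreducible constituents of $H^1(C,\bC)$ under the connected algebraic
monodromy group of $Z$ have the same dimension (Lemma \ref{structure}). Call
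this dimension $m$.

\begin{theorem}[{Theorem \ref{main}}]\label{i1}
With the above notation, $\dim Z\leq 3m/2$. If the Hodge bundle of the family
contains a nonzero flat subbundle, then $\dim Z\leq m-1$.
\end{theorem}

For $Z=\cM_g$ we have $m=2g$ and $\dim Z=3g-3$, so the constant $3/2$ cannot be
lowered. The hypothesis on the Jacobian cannot be dropped (Remark \ref{fano}).

The application to endomorphisms reads as follows.

\begin{theorem}[{Theorem \ref{fields} and Proposition \ref{sharp}}]\label{i2}
Let $Z$ and $C$ be as above, and let $E\subset\End(J(C))\otimes\bQ$ be a number
field of degree $n$.
\begin{enumerate}
\item We have $\dim Z\leq 3g/n$.
\item If some complex embedding of $E$ does not occur in $H^0(C,K_C)$, then
$\dim Z\leq 2g/n-1$. For every integral value of $2g/n\geq4$, equality is
attained in infinitely many genera.
\item If $E$ is totally real and $n<g$, then $\dim Z\leq3g/n-1$. For $g=2n$,
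equality is attained in infinitely many genera.
\end{enumerate}
\end{theorem}

Part (2) gives the exact answer to the problem, as a function of $g/n$, for
fields with a definite place. This is the setting of the examples of Catanese
and Dettweiler \cite{CD}. In general the theorem gives the answer only up to a
factor of about $3/2$. In particular, for totally real fields with $g/n\geq3$
we do not decide whether $2g/n+1$ is the maximum.

These results may be compared with those on the Coleman--Oort conjecture. De
Jong and Zhang \cite{dJZ}, together with Bainbridge and M\"oller \cite{BM} in
genus four, showed that for $g\geq4$ no Hilbert modular variety is generically
contained in the Jacobian locus. A recent preprint of Chen \cite{Ch} excludes
all special subvarieties of positive dimension for $g\geq1000$. Those theorems
say that certain intersections with the Jacobian locus are proper, whereas
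Theorem \ref{i1} bounds their dimension.

We now describe the proof. If $Z$ has too many moduli, one can deform $C$ in
$Z$ while keeping the periods of three holomorphic forms fixed. By Griffiths
transversality, a coordinate of the Ceresa normal function then stays fixed as
well. The Ax--Schanuel theorem allows this extra equation only if the
corresponding part of the normal function is flat. In that case a space of
forms with constant periods is closed under Massey products, and we show that
this forces the curves to cover a fixed curve.

Several of these ideas have earlier sources. The relation between the Ceresa
cycle and Massey products is due to Collino and Pirola \cite{CP}. Pirola
\cite{Pi} used the vanishing of Abel--Jacobi invariants in a large family to
constrain curves in a generic abelian variety. Families with trivial Massey
products are studied in \cite{PT}, \cite{GST}. The Ax--Schanuel theorem was
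applied to the Ceresa normal function by Gao and Zhang \cite{GZ}.

Section \ref{se2} collects the Hodge theory that is needed. Section \ref{se3}
is local, and contains the rigidity statement for Massey products (Proposition
\ref{closed}). In Section \ref{se4} we bound the dimension of the loci on which
two forms have constant periods (Theorem \ref{leaf}). Theorem \ref{i1} is
deduced in Section \ref{se5}, and Theorem \ref{i2} in Section \ref{se6}.

\section{Preliminaries}\label{se2}

\subsection{Monodromy of a family of curves}

From now on $Z$ is a smooth connected quasi-projective variety of dimension
$d\geq1$, and $f:\cC\to Z$ is a family of smooth projective curves $C_t$ of
genus $g\geq2$, with a section, whose moduli map is quasi-finite. Every
irreducible subvariety of $\cM_g$ of dimension $d$ is dominated by such a $Z$.
After a finite \'etale base change, the algebraic monodromy groups that appear
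below are connected. For a subvariety of $Z$, the monodromy group will always
mean the connected algebraic monodromy group of a desingularization.

Put $H=R^1f_*\bQ$ and let $G$ be its monodromy group. It is a semisimple
$\bQ$-group, and it is nontrivial because the period map is not constant. Fix a
small ball $B\subset Z$. Over $B$ we identify all the spaces $H^1(C_t,\bC)$
with a single symplectic space $H_\bC$, in which
$$V_t\ :=\ H^0(C_t,K_{C_t})$$
is a varying Lagrangian subspace. For $x_1,\dots,x_r\in H_\bC$, define the
\emph{isoperiodic locus}
$$I(x_1,\dots,x_r)\ :=\ \{t\in B\ \mid\ x_1,\dots,x_r\in V_t\}.$$

Consider an admissible graded-polarizable variation of mixed Hodge structure on
$Z$ with an integral lattice. Its Mumford--Tate group is constant outside a
countable union of proper analytic subsets. The points outside this union are
called \emph{Hodge generic}. At such a point, the monodromy group is a normal
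subgroup of the Mumford--Tate group \cite{An}. Hence, if an irreducible
subvariety $Z'\subset Z$ contains a Hodge generic point, then $Z'$ and $Z$ have
the same generic Mumford--Tate group, and the monodromy group of $Z'$ is normal
in that of $Z$.

\begin{lemma}\label{structure}
Assume that the very general Jacobian of the family is isotypic, and let
$G_1,\dots,G_s$ be the $\bQ$-simple factors of $G$.
\begin{enumerate}
\item All irreducible constituents $A$ of the $G$-module $H_\bC$ have the same
dimension $m$. Each is a tensor product $A_1\otimes\dots\otimes A_s$, where
$A_j$ is an irreducible $G_j$-module of dimension at least two.
\item The space $H_\bC$ is a direct sum of irreducible complex subvariations of
Hodge structure. If $A$ is any such subvariation and $0\neq V_t\cap A\neq A$,
then there is an index $j$ such that
$$V_t\cap A\ =\ V'_t\otimes\bigotimes_{i\neq j}A_i \qquad (t\in B),$$
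for a holomorphically varying subspace $V'_t\subset A_j$.
\end{enumerate}
\end{lemma}

\begin{proof}
By hypothesis, $H$ is an isotypic rational representation of the generic
Mumford--Tate group. So its complex irreducible constituents are Galois
conjugate. Each of them is isotypic under the normal subgroup $G$, since the
Mumford--Tate group is connected. Thus the constituents under $G$ are Galois
conjugate too. Each $G_j$ is defined over $\bQ$ and acts nontrivially on $H$,
so it acts nontrivially on every constituent. This gives (1).

The decomposition in (2) is \cite[Proposition 1.13]{De}. The grading operator
of the Hodge decomposition of $A$ normalizes the Lie algebra of each $G_j$.
Derivations of a semisimple Lie algebra are inner, so by Schur's lemma this
operator is a scalar plus a sum of semisimple operators, one on each factor
$A_j$. It has exactly two eigenvalues, so exactly one of these summands is not
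scalar. By continuity, its index does not depend on $t$.
\end{proof}

\subsection{The Ceresa normal function}

Embed $C_t$ in its Jacobian using the section, and let $C_t^-$ be its image
under $-1$. For $t\in B$ choose a continuous family of $3$-chains $\Gamma_t$
whose boundary is the Ceresa cycle $C_t-C_t^-$. View elements of
$\Lambda^3H_\bC$ as translation invariant forms on the Jacobian, and set
$$\nu_t(\xi)\ :=\ \int_{\Gamma_t}\xi,\qquad \xi\in F^2_t\Lambda^3H_\bC .$$
This is a lift of the Ceresa normal function. The normal function corresponds
to an admissible variation of mixed Hodge structure
$$0\longrightarrow\bQ\longrightarrow\cE\longrightarrow
\Lambda^3H(1)\longrightarrow0 .$$
In the flat splitting over $B$ given by $\Gamma_t$, the space $F^1_t\cE$
consists of the pairs $(\nu_t(\xi),\xi)$. Griffiths transversality has the
following consequence:
\begin{equation}\label{trans}
\parbox{0.8\textwidth}{if a fixed class $\xi$ lies in $F^3_t\Lambda^3H_\bC$ for
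all $t$ in a connected analytic subset of $B$, then $\nu_t(\xi)$ is constant on
that subset.}
\end{equation}

Let $N$ be the $G$-stable complement of the invariants in $\Lambda^3H$. It is a
subvariation, and we write $\xi_N$ for the component of $\xi$ in $N_\bC$. Let
$\cE_N\subset\cE$ be the inverse image of $N(1)$, and put
$$\cV\ :=\ H\oplus\cE_N.$$
From now on, ``Hodge generic'' refers to $\cV$. The monodromy group
$\widehat G$ of $\cV$ is an extension of $G$ by a $G$-stable vector subspace
$U\subset N^\vee$. An element $u\in U$ acts trivially on $H$, and acts on
$\cE_N$ by $(a,\xi)\mapsto(a+u(\xi),\xi)$.

\begin{lemma}\label{flat}
Let $\xi\in F^3_{t_0}\Lambda^3H_\bC$ for some $t_0\in B$, and assume that
$u(\xi_N)=0$ for all $u\in U$. Then $\nu_t(\xi)$ is constant on the set of
$t\in B$ with $\xi\in F^2_t\Lambda^3H_\bC$.
\end{lemma}

\begin{proof}
The Hodge structure on the invariants is constant. Hence $\xi-\xi_N$ lies in
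$F^3_t$ for every $t$, and $\nu_t(\xi-\xi_N)$ is constant by \eqref{trans}.

The unipotent radical $U$ of $\widehat G$ is normalized by the generic
Mumford--Tate group. So its annihilator $N'\subset N$ is a subvariation. The
monodromy of the inverse image $\cE_{N'}$ of $N'(1)$ factors through the
semisimple group $G$. Therefore the restriction map
$$H^0(Z,\cE_{N'}^\vee)\longrightarrow\bQ$$
is onto. By the theorem of the fixed part \cite{SZ} it is a morphism of mixed
Hodge structures, so it is onto on $F^0$. This yields a flat retraction
$\cE_{N',\bC}\to\bC$ that kills $F^1_t$ for all $t$. Over $B$ it has the form
$(a,\xi')\mapsto a-\lambda(\xi')$ for a fixed linear form $\lambda$. Since
$\xi_N\in N'_\bC$, we get $\nu_t(\xi_N)=\lambda(\xi_N)$ whenever
$\xi\in F^2_t$.
\end{proof}

\subsection{The Ax--Schanuel theorem}

Fix $t_0\in B$. The linear isomorphisms $\cV_{t,\bC}\to\cV_{t_0,\bC}$, for
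$t\in Z$, form an algebraic fibre bundle over $Z$. The parallel transports form
a leaf $\Sigma$ of its flat connection. The Zariski closure $\cP$ of $\Sigma$
is a principal $\widehat G(\bC)$-bundle over $Z$. We use the following form of
the Ax--Schanuel theorem, which holds for every admissible graded-polarizable
integral variation of mixed Hodge structure.

\begin{theorem}[{\cite[Theorem 1.1]{BT}}]\label{AS}
Let $Y\subset\cP$ be an irreducible algebraic subvariety, and let $L$ be an
irreducible analytic component of $Y\cap\Sigma$. If
$\dim Y<\dim L+\dim\widehat G$, then the image of $L$ in $Z$ lies in a proper
weakly special subvariety. In particular, it lies in an irreducible subvariety
on which the monodromy group of $\cV$ is smaller than $\widehat G$.
\end{theorem}

\section{Massey products of forms with constant periods}\label{se3}

In this section $\Delta\subset B$ is a holomorphic disc with coordinate $t$,
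and $W\subset H_\bC$ is a fixed subspace contained in $V_t$ for all
$t\in\Delta$.

The family of Jacobians over $\Delta$ is canonically trivial as a family of
real tori. So every $z\in H_\bC$ defines a closed $1$-form on its total space.
Let $\widetilde z$ be the pullback of this form to the surface
$\cC_\Delta=f^{-1}(\Delta)$. For $x\in W$ the form $\widetilde x$ is
holomorphic, because it comes from the differential of the holomorphic function
defined by $x$ on the bundle with fibres $V_t^\vee$. For $x,y\in W$ define the
\emph{Massey product} $\mu_t(x,y)\in V_t$ by
$$\widetilde x\wedge\widetilde y\ =\ dt\wedge\mu_t(x,y).$$
In local coordinates $(t,\zeta)$ on $\cC_\Delta$, let $h_x$ be the coefficient
of $dt$ in $\widetilde x$. Then
\begin{equation}\label{local}
\mu_t(x,y)\ =\ h_x\,y-h_y\,x .
\end{equation}

The next lemma is a case of the formula of Collino and Pirola \cite{CP}.

\begin{lemma}\label{derivative}
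For $x,y\in W$ and $z\in H_\bC$,
$$\frac{d}{dt}\,\nu_t(x\wedge y\wedge z)\ =\
\pm2\int_{C_t}\mu_t(x,y)\wedge z .$$
\end{lemma}

\begin{proof}
The class $x\wedge y\wedge z$ lies in $F^2_t$ for all $t\in\Delta$. Apply
Stokes' theorem to the $4$-chain swept out by $\Gamma_t$ over a path in
$\Delta$. It shows that the variation of $\nu_t(x\wedge y\wedge z)$ is, up to
sign, the integral of the corresponding closed $3$-form over the chain swept
out by $C_t-C_t^-$. The $3$-form is odd under $-1$. So this integral is twice
that of
$\widetilde x\wedge\widetilde y\wedge\widetilde z
=dt\wedge\mu_t(x,y)\wedge\widetilde z$
over the chain swept out by $C_t$.
\end{proof}

We now show that a space which is closed under Massey products has trivial
Massey products. The first step of the argument is that of Green's $K_{p,1}$
theorem \cite{Gr}. Rational normal curves are a genuine exception to first
order, and they are excluded by differentiating once more.

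\begin{lemma}\label{trivial}
Assume that $w:=\dim W\geq2$ and that $\mu_t(W,W)\subset W$ for all
$t\in\Delta$. Then there are linear forms $a_t\in W^\vee$, holomorphic in $t$,
such that
\begin{equation}\label{triv}
\mu_t(x,y)\ =\ a_t(x)\,y-a_t(y)\,x\qquad(x,y\in W).
\end{equation}
\end{lemma}

\begin{proof}
Define $a_t(x)=\operatorname{tr}\mu_t(x,\cdot)/(w-1)$. This is the only linear
form that can satisfy \eqref{triv}. Let $X_t\subset\bP(W^\vee)$ be the image of
$C_t$ under the linear system $W$. It is an irreducible nondegenerate curve.

Suppose first that $\deg X_t\geq w$, and take a general $x\in W$. If $p$ is a
zero of $x$, then \eqref{local} gives
$$\mu_t(x,y)(p)\ =\ h_x(p)\,y(p)\qquad(y\in W).$$
So every point of the hyperplane section $X_t\cap\{x=0\}$ is an eigenvector for
the transpose of the endomorphism $\mu_t(x,\cdot)$ of $W/\langle x\rangle$. By
the general position theorem \cite[Ch. III, \S1]{ACGH}, this section consists
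of at least $w$ points of $\bP^{w-2}$ in linearly general position. Hence the
endomorphism is a scalar, which must be $a_t(x)$. For general $x$ and $y$, the
difference of the two sides of \eqref{triv} therefore lies in
$\langle x\rangle\cap\langle y\rangle=0$. Thus \eqref{triv} holds at $t$.

The set of $t$ where \eqref{triv} fails is open. Suppose that it is not empty.
On this set $X_t$ is a rational normal curve. After shrinking, there is a basis
$x_0(t),\dots,x_{w-1}(t)$ of $W$, holomorphic in $t$, such that
$$x_j(t)\ =\ r^j\,x_0(t)\quad\text{on }C_t,$$
where $r$ is a meromorphic function on the family, nonconstant on each fibre.
Indeed, choose three general local sections of the family. Let $x_j(t)$ vanish
to order $j$ along the first and to order $w-1-j$ along the second, and
normalize it along the third.

Write $x_0(t)=\varphi\,d\zeta$ and $h_j=h_{x_j(t)}$. There are polynomials
$k_j$ and $l_j$ of degree at most $w-1$, with coefficients depending on $t$,
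such that
$$\mu_t(x_j,x_0)\ =\ k_j(r)\,x_0,\qquad \frac{dx_j}{dt}\ =\ l_j(r)\,x_0 .$$
Here the derivative is taken in the fixed vector space $W$. We have $k_0=0$,
and \eqref{local} gives
\begin{equation}\label{hj}
h_j\ =\ k_j(r)+h_0r^j .
\end{equation}
Since the forms $\widetilde x$ are closed,
$$\partial_t(\varphi r^j)\ =\ \partial_\zeta h_j+\varphi\,l_j(r).$$
Consider the vectors $\gamma=(r^j)_j$, $k=(k_j)_j$ and $l=(l_j)_j$, and let a
prime denote $d/dr$. Substituting \eqref{hj} in the last equation, we obtain
\begin{equation}\label{second}
(\partial_\zeta r)\,k'+\varphi\,l\ =\
(\partial_t\varphi-\partial_\zeta h_0)\,\gamma
+(\varphi\,\partial_tr-h_0\,\partial_\zeta r)\,\gamma' .
\end{equation}

Now fix $t$. Let $\lambda$ be a linear form with coefficients in $\bC(r)$ that
kills $\gamma$ and $\gamma'$. By \eqref{second},
$$\lambda(k')\,dr+\lambda(l)\,x_0\ =\ 0\quad\text{on }C_t.$$
A nonzero holomorphic form on $C_t$ is never the pullback of a rational form on
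$\bP^1$. So $\lambda(l)=0$, and then $\lambda(k')=0$. Hence $k'$ is a
combination of $\gamma$ and $\gamma'$ over $\bC(r)$. As $k_0=0$, this means
that
$$k_j'\ =\ j\,k_1'\,r^{j-1}\qquad(1\leq j\leq w-1).$$
Since $\deg k_{w-1}\leq w-1$, the polynomial $k_1'$ is a constant $b$. Thus
$k_j=br^j+c_j$ with $c_j\in\bC$, for all $0\leq j\leq w-1$. Now \eqref{local}
and \eqref{hj} give $\mu_t(x_i,x_j)=c_ix_j-c_jx_i$. So \eqref{triv} holds at
$t$, which is a contradiction.
\end{proof}

The remaining step is the tubular Castelnuovo--de Franchis argument of
\cite{GST}.

\begin{proposition}\label{closed}
Assume that $\dim W\geq2$ and that $\mu_t(W,W)\subset W$ for all $t\in\Delta$.
Then there is a curve $D$ of positive genus which is covered by $C_t$ for all
$t$ in a nonempty open subset of $\Delta$.
\end{proposition}

\begin{proof}
Take independent $x,y\in W$. By Lemma \ref{trivial}, the closed holomorphic
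forms
$$\alpha=\widetilde x-a_t(x)\,dt,\qquad\beta=\widetilde y-a_t(y)\,dt$$
satisfy $\alpha\wedge\beta=0$. So $\alpha=r\beta$ for a meromorphic function
$r$ on $\cC_\Delta$, which is nonconstant on the fibres. Differentiating gives
$dr\wedge\beta=0$. Hence $\beta=\rho\,dr$ with $\rho$ meromorphic, and
$d\rho\wedge dr=0$.

Near a general point, $(t,r)$ are coordinates and $\rho$ depends only on $r$.
Therefore, for $t$ in a small disc, the images of the maps
$(r,\rho):C_t\to\bP^1\times\bP^1$ share an open piece, and so they coincide.
Let $D$ be the normalization of this curve. The rational form $\rho\,dr$ on $D$
pulls back to $y$, so it is holomorphic and nonzero.
\end{proof}

\section{The dimension of the isoperiodic loci}\label{se4}

Let $\delta$ be the largest dimension of an irreducible subvariety of $Z$ that
contains a Hodge generic point and on which the monodromy group of $H$ is
smaller than $G$. Points are allowed, so $0\leq\delta<d$. If $G$ is
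$\bQ$-simple, such a subvariety has trivial monodromy group, and hence
$\delta=0$.

\begin{proposition}\label{three}
Let $x,y,z\in H_\bC$ and $\xi=x\wedge y\wedge z$. Assume that $I(x,y,z)$ has an
irreducible component $L$ with $\dim L>\delta$ that contains a Hodge generic
point. Then $u(\xi_N)=0$ for all $u\in U$.
\end{proposition}

\begin{proof}
Identify $B$ with an open subset of $\Sigma$. Let $Y\subset\cP$ be the set of
frames $p$, over any $t\in Z$, such that $x,y,z\in p(V_t)$. This set is
algebraic because the Hodge filtration is algebraic. It is stable under
$U_\bC$, and $Y\cap B=I(x,y,z)$. Choose an irreducible component $Y_1$ of $Y$
containing $L$. Since $\Sigma$ has codimension $\dim\widehat G$ in the smooth
variety $\cP$,
\begin{equation}\label{expected}
\dim Y_1\ \leq\ \dim L+\dim\widehat G .
\end{equation}

For $p\in Y$ there is a unique number $\chi(p)$ such that
$(\chi(p),\xi_N)\in p(F^1_t\cE_N)$. The function $\chi$ is regular on $Y$, and
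$$\chi(up)\ =\ \chi(p)+u(\xi_N)\qquad(u\in U_\bC).$$
On $L$ it equals $\nu_t(\xi_N)$, which is constant by \eqref{trans}.

Suppose that $u(\xi_N)\neq0$ for some $u\in U$. The connected group $U_\bC$
preserves $Y_1$, so $\chi$ is not constant on $Y_1$. Hence $L$ lies in an
irreducible hypersurface $Y_2$ of $Y_1$. By \eqref{expected}, Theorem \ref{AS}
applies to $Y_2$. So $L$ lies in an irreducible subvariety $Z'\subset Z$ on
which the monodromy group $\widehat G'$ of $\cV$ is smaller than $\widehat G$.

As $Z'$ contains a Hodge generic point, $\widehat G'$ is normal in
$\widehat G$. As $\dim Z'>\delta$, it maps onto $G$. So it contains the
commutator subgroup $[\widehat G',U]$, which is all of $U$ because $N^\vee$ has
no nonzero $G$-invariants. Thus $\widehat G'=\widehat G$, a contradiction.
\end{proof}

\begin{theorem}\label{leaf}
Assume that the very general Jacobian of the family is isotypic. Let $c$ be a
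number such that each $V_t$, $t\in B$, is spanned by vectors $z$ for which
$I(z)$ is locally defined by at most $c$ equations. Let $x,y\in H_\bC$ be
linearly independent, and let $L$ be an irreducible component of $I(x,y)$ that
contains a Hodge generic point. Then
$$\dim L\ \leq\ \delta+c .$$
\end{theorem}

\begin{proof}
Suppose that $\dim L>\delta+c$, and put $W=\bigcap_{t\in L}V_t$. Then
$\dim W\geq2$. Since the $V_t$ are Lagrangian, $W^\perp=\sum_{t\in L}V_t$.

Take $x',y'\in W$, a Hodge generic point $t_1\in L$, and one of the spanning
vectors $z\in V_{t_1}$. The set $L\cap I(z)\subset I(x',y',z)$ has dimension
greater than $\delta$ at $t_1$. By Proposition \ref{three} and Lemma
\ref{flat}, the function $\nu_t(x'\wedge y'\wedge z)$ is constant on the whole
of $L$. The Hodge generic points are dense in $L$, so these vectors $z$ span
$W^\perp$.

Choose a disc $\Delta\subset L$ through a smooth Hodge generic point. By Lemma
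\ref{derivative}, $\mu_t(x',y')$ is orthogonal to $W^\perp$, so it lies in $W$.
Proposition \ref{closed} now gives a curve $D$ of positive genus that is
covered by $C_t$ for all $t$ in an open subset of $\Delta$.

For all but countably many of these $t$, the Jacobian $J(C_t)$ is isotypic. It
is then isogenous to a power of a simple factor of $J(D)$. There are only
countably many principally polarized abelian varieties with this property. By
the Torelli theorem, this contradicts the quasi-finiteness of the moduli map.
\end{proof}

\section{The number of moduli in terms of the monodromy}\label{se5}

\begin{theorem}\label{main}
Assume that the very general Jacobian of the family is isotypic, and let $m$ be
as in Lemma \ref{structure}.
\begin{enumerate}
\item We have $d\leq3m/2$. If $G$ is not $\bQ$-simple, then $d\leq3m/2-1$.
\item If the Hodge bundle $f_*K_{\cC/Z}$ contains a nonzero subbundle that is
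flat for the Gauss--Manin connection, then $d\leq m-1$.
\end{enumerate}
\end{theorem}

\begin{proof}
Fix a Hodge generic point $t\in B$. For an irreducible subvariation
$A\subset H_\bC$, let $q_A$ be the codimension of $V_t\cap A$ in $A$. Then
$q_{\overline A}=m-q_A$. For $z\in A$, the locus $I(z)$ is locally defined by
$q_A$ equations.

In the situation of (2), the flat subbundle contains an irreducible
constituent, which has dimension $m\geq2$. So in that case
\begin{equation}\label{whole}
I(x,y)=B\quad\text{for some linearly independent }x,y .
\end{equation}

Assume first that $G$ is $\bQ$-simple, so that $\delta=0$. Only the $A$ with
$q_A\leq m-1$ contribute to $V_t$. So Theorem \ref{leaf} applies with $c=m-1$,
and (2) follows from \eqref{whole}.

To prove (1), let $q$ be the smallest of the numbers $q_A$. Then $q\leq m/2$,
and $q_A\leq m-q$ for all $A$. So Theorem \ref{leaf} also applies with $c=m-q$.
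If $m-q\geq2$, take independent $x,y\in V_t\cap A$, where $q_A=q$. Otherwise
$m=2$ and all $q_A$ are equal to $1$. In that case take nonzero $x,y\in V_t$ in
two different summands of $H_\bC$, which is possible as $g\geq2$. In both cases
$I(x,y)$ has dimension at least $d-2q$ at $t$. Therefore $d-2q\leq m-q$, that
is,
$$d\ \leq\ m+q\ \leq\ 3m/2 .$$

Now assume that $G$ has $s\geq2$ simple factors, and argue by induction on $d$.
We first bound $\delta$. If $\delta>0$, let $Z'$ be a subvariety of dimension
$\delta$ as in the definition of $\delta$. Its very general Jacobian is
isotypic. Its monodromy group is the product of some, but not all, of the
$G_j$. By Lemma \ref{structure}, the irreducible constituents for $Z'$ have
dimension at most $m/2$. The inductive hypothesis gives
\begin{equation}\label{ind}
\delta\leq3m/4,\qquad\text{and }\ \delta\leq m/2-1\ \text{ in the situation of
(2)}.
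\end{equation}
These inequalities also hold if $\delta=0$.

Let $A$ be an irreducible subvariation with $0<q_A<m$. By Lemma
\ref{structure} we can write
$$A=A'\otimes A'',\qquad V_t\cap A=V'_t\otimes A'',$$
with $\dim A'\leq m/2$ and $\dim A''\geq2$. For a nonzero decomposable vector
$z'\otimes z''$, the locus $I(z'\otimes z'')$ is given by the condition
$z'\in V'_t$. This amounts to at most $m/2-1$ equations. So Theorem \ref{leaf}
applies with $c=m/2-1$, and (2) follows from \eqref{whole} and \eqref{ind}.

Such a subvariation $A$ exists because the period map is not constant.
Replacing it by its complex conjugate if necessary, we may assume that $V'_t$
has codimension at most $m/4$ in $A'$. Take $0\neq z'\in V'_t$ and independent
$x,y\in z'\otimes A''$. Then $I(x,y)$ has dimension at least $d-m/4$ at $t$.
Theorem \ref{leaf} and \eqref{ind} give
$$d\ \leq\ \frac m4+\frac{3m}4+\frac m2-1\ =\ \frac{3m}2-1 .$$
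This proves (1).
\end{proof}

\begin{remark}\label{fano}
Consider the $(\mathbb Z/2)^3$-covers of $\bP^1$ branched at seven points,
whose local monodromies are the seven nonzero elements of the group. They have
genus $7$ and depend on four moduli. Each of the seven intermediate double
covers of $\bP^1$ has genus one, so the Jacobian is isogenous to a product of
seven elliptic curves. All constituents have dimension $2$, and yet $d=4$. Thus
Theorem \ref{main} fails if the Jacobian is not assumed to be isotypic.
\end{remark}

\section{Jacobians with multiplication by a number field}\label{se6}

\begin{theorem}\label{fields}
Assume that the very general Jacobian $J$ of the family is isotypic, and that
$\End(J)\otimes\bQ$ contains a number field $E$ of degree $n$, with the same
identity.
\begin{enumerate}
\item We have $d\leq3g/n$.
\item If some embedding $\sigma:E\to\bC$ does not occur in the action of $E$ on
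the holomorphic $1$-forms, then $d\leq2g/n-1$.
\item If $E$ is totally real and $n<g$, then $d\leq3g/n-1$.
\end{enumerate}
\end{theorem}

\begin{proof}
The field $E$ commutes with the generic Mumford--Tate group, so it acts on the
variation $H$. Its eigenspaces $H_\sigma\subset H_\bC$ are subvariations of
rank $2g/n$. Hence $m$ divides $2g/n$, and (1) follows from Theorem
\ref{main}(1). If $V_t\cap H_\sigma=0$, then $H_{\overline\sigma}\subset V_t$
for all $t$. So (2) follows from Theorem \ref{main}(2).

For (3), note that each $H_\sigma$ is a real subvariation. So it is a
symplectic subspace of dimension $2k$, where $k=g/n\geq2$, and
$V_t\cap H_\sigma$ is Lagrangian in it. If $G$ is not $\bQ$-simple, Theorem
\ref{main}(1) gives $d\leq3k-1$.

If $G$ is $\bQ$-simple, Theorem \ref{leaf} applies with $\delta=0$ and $c=k$.
Take a Hodge generic point $t$ and independent $x,y\in V_t\cap H_\sigma$. In
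the Lagrangian Grassmannian of $H_\sigma$, the subspaces containing $x$ and $y$
form a submanifold of codimension
$$\frac{k(k+1)}2-\frac{(k-2)(k-1)}2\ =\ 2k-1 .$$
So $I(x,y)$ has dimension at least $d-2k+1$ at $t$, and therefore
$d-2k+1\leq k$.
\end{proof}

Finally, we compare these bounds with the known examples.

\begin{proposition}\label{sharp}
For every integral value of $2g/n\geq4$, equality holds in Theorem
\ref{fields}(2) for families of arbitrarily large genus. The same is true in
(3) for $g=2n$, and in (1) for $g=n$.
\end{proposition}

\begin{proof}
Let $e\geq4$ be an integer and let $p>e+1$ be a prime. Consider the curves
$$y^p\ =\ P(x),$$
where $P$ has degree $e+1$ and distinct roots. They have genus $g=(p-1)e/2$ and
depend on $e-1$ moduli. The field $E=\bQ(\zeta_p)$, of degree $n=p-1$, acts on
their Jacobians, and $2g/n=e$. For $1\leq j\leq p-1$, the eigenspace of
holomorphic forms spanned by the $x^i\,dx/y^j$ has dimension
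$\lfloor j(e+1)/p\rfloor$. This is zero for $j=1$. Zarhin \cite{Za} proved that
the endomorphism ring of the Jacobian is $\mathbb Z[\zeta_p]$ whenever $P$ has
degree at least five and full symmetric Galois group. So the very general
Jacobian is simple, and equality holds in (2).

Next let $p\geq7$ be a prime and let $k\geq1$. Take a cyclic \'etale cover of
degree $p$ of a hyperelliptic curve of genus $k+1$, and divide it by a lift of
the hyperelliptic involution. The quotient has genus $g=k(p-1)/2$. Its Jacobian
has multiplication by $\bQ(\zeta_p+\zeta_p^{-1})$, which has degree $n=g/k$.
These Jacobians depend on $2k+1$ moduli, and the very general one is simple;
see \cite{NOPS}, and also \cite{El}, \cite{AP}. For $k=2$ this gives equality
in (3), and for $k=1$ it gives equality in (1).
\end{proof}

\end{document}
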